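# Equivalence of Erasing Pattern Languages Is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equivalence of erasing pattern languages is undecidable over every finite alphabet with at least two letters, even when one of the two patterns is fixed. The same construction shows that erasing pattern languages are not learnable in the limit from positive data over any such alphabet. This was previously known only for two, three and four letters. We also determine, up to a constant factor, the variable frequency at which these phenomena begin. Over $q$ letters, patterns whose variables occur at most $(q-3)/2$ times have decidable equivalence, are learnable, and have finite teaching sets. All three properties fail at frequency $6q+O(1)$.

## 1. Introduction

A *pattern* is a word over an alphabet $\Sigma$ of constants and an infinite set $X$ of variables. Its *erasing pattern language* $L(\alpha)$ consists of the words obtained by replacing each variable, consistently, by a possibly empty word over $\Sigma$. The *frequency* of a pattern is the largest number of occurrences of any one variable. We write $\mathcal P_m$ for the class of patterns over $\Sigma$ of frequency at most $m$.

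For Angluin's non-erasing pattern languages, equivalence is easy to decide and the whole class is learnable from positive data [1]. For the erasing languages, introduced by Shinohara [17], the corresponding questions became the two central problems of the subject.

### Previous results

**Equivalence.** Whether $L(\alpha)=L(\beta)$ is decidable has been open since the work of Jiang et al. [8, 9]. Jansen et al. [7], writing in 2026, call it the most significant open problem among decision problems for patterns. The following was known.

- Inclusion is undecidable when the alphabet is part of the input [9]. It is also undecidable over each fixed finite alphabet with at least two letters [5], even with a bounded number of variables [3].
- Equivalence is decidable for constant-free patterns [9], and when two letters of $\Sigma$ occur in neither pattern [13].
- Ohlebusch and Ukkonen [13] conjectured that, for $|\Sigma|\ge3$, two patterns are equivalent exactly when each is a morphic image of the other. Reidenbach [15] refuted this for three and four letters.
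- Equivalence becomes undecidable if patterns are extended with regular constraints or with length constraints (Nowotka and Wiedenhöft [12]).

**Learning and teaching.** Mitchell [11] proved learnability over unary and infinite alphabets. Reidenbach proved non-learnability over two letters [14] and over three and four letters [16]. He also showed that constant-free patterns are learnable over three or more letters [16]. For the full class, finite alphabets with five or more letters remained open; see [18] for a recent account.

Gao [6] asked how a bound on frequency affects teaching. He showed that over an infinite alphabet every pattern in $\mathcal P_m$ has a finite teaching set within $\mathcal P_m$, and that this fails over two letters for $m\ge4$. He left the remaining cases over finite non-unary alphabets as the most delicate open questions.

### New results

Throughout, $\Sigma$ is finite and $q=|\Sigma|\ge2$.

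**Theorem A.** *Equivalence of erasing pattern languages over $\Sigma$ is undecidable. More precisely, it is $\Pi^0_1$-complete, and it remains so under either of the following restrictions.*

1. *One pattern is a fixed pattern $\beta_\Sigma$, and the other has only three more variables than $\beta_\Sigma$.*
2. *Both patterns have frequency at most $2q+C$, where $C$ is an absolute constant.*

**Theorem B.** *The erasing pattern languages over $\Sigma$ are not learnable in the limit from positive data, even by a non-computable learner. This already holds for $\mathcal P_m$ whenever $m\ge 6q+57$. For these $m$, some pattern in $\mathcal P_m$ has no finite teaching set within $\mathcal P_m$.*

**Theorem C.** *If $q\ge2m+3$, then equivalence is decidable on $\mathcal P_m$, the class $\mathcal P_m$ is learnable in the limit from positive data, and each of its patterns has a finite teaching set within $\mathcal P_m$.*

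Equivalence is decidable over a unary alphabet, where the languages are effectively regular, and over an infinite alphabet [13]. Both classical problems are therefore settled for all alphabet sizes: each has a positive answer exactly when the alphabet is unary or infinite.

### Method

Equivalent patterns contain the same sequence of constants. A reduction therefore cannot put a machine in one pattern and its input in the other, as the reductions for inclusion do. We instead compare a pattern with a copy from which a few variables have been deleted, and ask whether those variables are redundant.

The basic device is a pair of subpatterns
$$x_1\,a\,p\,z\,y\qquad\text{and}\qquad x_2\,a\,z\,y .$$
The value of $z$ can always be absorbed into $y$. If that value contains an $a$, the constant $a$ can be matched there instead, and then $p$ can be erased as well. A second device computes a disjunction: it lets one further occurrence of $z$ be absorbed as soon as any one of several such variables $p$ has been erased. Together they make $z$ redundant whenever its value contains one of a list of forbidden factors.

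Several ingredients have precedents. Matching a constant inside the value of a variable underlies the examples in [5, 15, 16]. Describing faulty computations by patterns comes from [9, 5, 3], and our arithmetic encoding of machines is Conway's [4]. Section 5 uses Reidenbach's passe-partout method [14]. Section 6 adapts coding arguments from [9, 13, 16] and a lemma of Gao [6].

## 2. Preliminaries

Fix distinct letters $a,b\in\Sigma$. A *factor* is a contiguous subword. A word is *unbordered* if no nonempty proper prefix of it is also a suffix. For convenience we allow the empty pattern.

A *morphism* is always an endomorphism of $(\Sigma\cup X)^*$ that fixes every constant. A *substitution* is a morphism with values in $\Sigma^*$. Thus $L(\alpha)$ is the set of images of $\alpha$ under substitutions. If $\beta$ is a morphic image of $\alpha$, then $L(\beta)\subseteq L(\alpha)$.

Membership in $L(\alpha)$ and being a morphic image of $\alpha$ are both decidable by exhaustive search. In particular, equivalence is in $\Pi^0_1$. We write $\alpha(\varepsilon)$ for the word obtained by erasing all variables. It is the unique shortest word of $L(\alpha)$.

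A class of languages is *learnable in the limit from positive data* if some learner, given longer and longer prefixes of any enumeration of a language in the class, converges to a correct description of that language. A *telltale* for $L$ is a finite set $F\subseteq L$ such that no $L'$ in the class satisfies $F\subseteq L'\subsetneq L$. We use two facts from Angluin [2].

- If a class is learnable, even by a non-computable learner, then every member has a telltale.
- An indexed class of nonempty languages with uniformly decidable membership and uniformly computable telltales is learnable by a computable learner.

A *teaching set* for $\alpha$ within a class of patterns is a set of words, labelled by membership in $L(\alpha)$, such that every pattern of the class consistent with the labels generates $L(\alpha)$.

## 3. The construction

Let $Z$ be a finite set of variables with a distinguished element $z$. A *test* is a pair $(W,\delta)$, where $W\in Z^+$ and $\delta$ is a pattern. An assignment $h\colon Z\to\Sigma^*$ *triggers* this test if $h(W)$ has a factor in $L(\delta)$.

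Fix a list $T$ of tests $(W_1,\delta_1),\dots,(W_r,\delta_r)$, with $r\ge1$. We call $h$

- *admissible* if $h(z)\ne\varepsilon$ and $h$ triggers no test;
- *tame* if none of $h(z),h(W_1),\dots,h(W_r)$ has the factor $a^4$.

Rename variables so that the patterns $\delta_i$ share no variables with each other or with $Z$. For $1\le i\le r$, take fresh variables $s_i,\ p_i,\ y_i,\ t_{i-1},\ x_{i1},\dots,x_{i5}$. Put
$$t_r=z .$$
Define
$$
\begin{aligned}
A_i&=x_{i1}\;\delta_i\,s_i\;p_i\;W_i\,y_i, &\qquad C_i&=p_i\;x_{i3}\;p_i,\\
B_i&=x_{i2}\;\delta_i\,s_i\;W_i\,y_i, &\qquad D_i&=x_{i4}\;t_{i-1}\,t_i\,p_i\;x_{i5}.
\end{aligned}
$$
Let $K=13+\max_i|\delta_i|$, and let $\#$ abbreviate the constant word $ba^Kb$. Set
$$\alpha_T=t_0\prod_{i=1}^{r}\bigl(\#A_i\,\#B_i\,\#C_i\,\#D_i\bigr).$$
We call $t_0$ and the patterns $A_i,B_i,C_i,D_i$ the *components* of $\alpha_T$. Each variable $x_{ij}$ occurs only once in $\alpha_T$.

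Let $\beta_T$ be obtained from $\alpha_T$ by deleting all variables of $Z$. Then $L(\beta_T)\subseteq L(\alpha_T)$. Note that $\beta_T$ depends only on $\delta_1,\dots,\delta_r$, and not on $W_1,\dots,W_r$.

**Lemma 1 (erasure).** *Let $\sigma$ be a substitution whose restriction to $Z$ is not admissible. Then there is a substitution $\tau$ that erases every variable of $Z$ and satisfies $\tau(\alpha_T)=\sigma(\alpha_T)$.*

*Proof.* Start with the substitution $\tau$ that erases $Z$, sends each $y_i$ to $\sigma(W_iy_i)$, and agrees with $\sigma$ elsewhere. Then $\tau$ and $\sigma$ agree on every component except possibly $D_r$. If $\sigma(z)=\varepsilon$, they also agree on $D_r$, and we are done.

Otherwise some test $j$ is triggered. Write $\sigma(W_j)=u\,\rho(\delta_j)\,u'$, where $\rho$ is a substitution and $u,u'\in\Sigma^*$. Change $\tau$ to agree with $\rho$ on the variables of $\delta_j$, and set
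$$
\begin{gathered}
\tau(s_j)=\tau(p_j)=\varepsilon,\qquad \tau(y_j)=u'\sigma(y_j),\qquad \tau(x_{j3})=\sigma(C_j),\\
\tau(x_{j1})=\sigma(x_{j1}\delta_js_jp_j)\,u,\qquad \tau(x_{j2})=\sigma(x_{j2}\delta_js_j)\,u .
\end{gathered}
$$
Then
$$\tau(A_j)=\sigma(x_{j1}\delta_js_jp_j)\,u\,\rho(\delta_j)\,u'\,\sigma(y_j)=\sigma(A_j).$$
Likewise $\tau(B_j)=\sigma(B_j)$ and $\tau(C_j)=\sigma(C_j)$. Finally, set
$$
\begin{aligned}
\tau(t_i)&=\varepsilon &&(j\le i\le r),\\
\tau(x_{j5})&=\sigma(t_jp_jx_{j5}),\\
\tau(x_{i4})&=\sigma(x_{i4}t_{i-1}t_i) &&(j<i\le r).
\end{aligned}
$$
This gives $\tau(D_i)=\sigma(D_i)$ for all $i\ge j$. No other component contains a variable whose value was changed. ∎

**Lemma 2 (rigidity).** *Let $h$ be admissible and tame. Then there is a word $R\in L(\alpha_T)$ such that every substitution $\tau$ with $\tau(\alpha_T)=R$ satisfies $\tau(z)=h(z)$.*

*Proof.* For $1\le i\le r$, let $M_i=a^4b$ if $r-i$ is even, and $M_i=ba$ if $r-i$ is odd. Let $e_i\in\{a,b\}$ be different from the last letter of $M_i$. Let $\sigma$ agree with $h$ on $Z$, put
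$$\sigma(p_i)=\sigma(t_{i-1})=M_i,\qquad \sigma(s_i)=e_i\qquad(1\le i\le r),$$
and let $\sigma$ erase all other variables. Then
$$M_i\text{ is unbordered and is not a factor of }\sigma(t_i). \tag{1}$$
For $i<r$ this holds because $\sigma(t_i)=M_{i+1}$. For $i=r$ it holds because $h$ is tame.

Put $R=\sigma(\alpha_T)$, and suppose that $\tau(\alpha_T)=R$.

*Step 1: the components align.* We have $\sigma(t_0)=M_1$ and
$$
\begin{aligned}
\sigma(A_i)&=\delta_i(\varepsilon)\,e_i\,M_i\,h(W_i), &\qquad \sigma(C_i)&=M_iM_i,\\
\sigma(B_i)&=\delta_i(\varepsilon)\,e_i\,h(W_i), &\qquad \sigma(D_i)&=M_i\,\sigma(t_i)\,M_i .
\end{aligned}
$$
By tameness and the choice of $K$, none of these words contains $a^K$. Since $\#$ begins and ends with $b$, the only occurrences of $\#$ in $R$ are the $4r$ displayed separators. Under $\tau$, the $4r$ separators of $\alpha_T$ must occupy these occurrences in order. Hence $\tau$ and $\sigma$ agree on every component.

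*Step 2: $\tau(p_i)=M_i$ for every $i$.* The equation $\tau(C_i)=M_iM_i$ shows that $\tau(p_i)$ is both a prefix and a suffix of $M_i$. So it equals $M_i$ or $\varepsilon$.

Suppose that $\tau(p_i)=\varepsilon$. Then $\tau(\delta_is_iW_iy_i)$ is a suffix of both $\sigma(A_i)$ and $\sigma(B_i)$. By the choice of $e_i$, the longest common suffix of these two words is $h(W_i)$. Thus $\tau(\delta_i)$ is a factor of $h(W_i)$, and $h$ triggers test $i$. This contradicts admissibility.

*Step 3: $\tau(t_i)=\sigma(t_i)$ for every $i$.* For $i=0$ this follows from Step 1. If it holds for $i-1$, then Step 2 and the component $D_i$ give
$$\tau(x_{i4})\,M_i\,\tau(t_i)\,M_i\,\tau(x_{i5})=M_i\,\sigma(t_i)\,M_i .$$
By (1), the right side contains only the two displayed occurrences of $M_i$. Hence $\tau(t_i)=\sigma(t_i)$.

Taking $i=r$ gives $\tau(z)=h(z)$. ∎

The words of $L(\beta_T)$ are exactly the images of $\alpha_T$ under substitutions that erase $Z$. The two lemmas therefore give the following.

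**Proposition 3.** *If $T$ has no admissible assignment, then $L(\alpha_T)=L(\beta_T)$. If $T$ has a tame admissible assignment, then $L(\alpha_T)\ne L(\beta_T)$.*

## 4. Undecidability

We now design tests whose admissible assignments encode halting computations.

### 4.1 An arithmetic halting problem

**Lemma 4** (after Conway [4]). *There are an integer $k\ge4$ and nonnegative integers $\lambda_i,\mu_i$ for $0\le i<k$, with $\mu_0=0$, such that the function*
$$g(kd+i)=\lambda_id+\mu_i\qquad(d\ge0,\ 0\le i<k)$$
*makes the set $H=\{n\ge1: g^\ell(n)=0\text{ for some }\ell\}$ $\Sigma^0_1$-complete.*

*Proof.* Fix a register machine for which the set of configurations leading to a halt is $\Sigma^0_1$-complete [10]. Its instructions have three forms:

- increment register $Q$ and go to $J$;
- if $Q>0$, decrement $Q$ and go to $J$, and otherwise go to $J'$;
- halt.

Assign distinct primes $P_I$ to the instructions and $P_Q$ to the registers. Let $k$ be the product of all these primes, so that $k\ge4$. Encode the configuration with instruction $I$ and register contents $(c_Q)$ as $P_I\prod_QP_Q^{c_Q}$.

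Suppose $n$ is divisible by exactly one instruction prime $P_I$, and $I$ is not a halt instruction. For an increment, put $f(n)=P_JP_Q/P_I$. For a conditional instruction, put $f(n)=P_J/(P_IP_Q)$ if $P_Q$ divides $n$, and $f(n)=P_{J'}/P_I$ otherwise. For all other $n$, put $f(n)=0$.

The value $f(n)$ depends only on $n\bmod k$, and both $kf(n)$ and $nf(n)$ are integers. So $g(n)=nf(n)$ has the required form, with $\lambda_i=kf(i)$ and $\mu_i=if(i)$. It maps the code of a configuration to the code of its successor, or to $0$ at a halt instruction. Thus $H$ is $\Sigma^0_1$-hard, and it is clearly recursively enumerable. ∎

### 4.2 Detecting errors

For nonnegative integers $n_0,\dots,n_\ell$, write
$$[n_0,\dots,n_\ell]=a\,b^{n_0}\,a\,b^{n_1}\cdots a\,b^{n_\ell}\,a .$$
Let $\mathcal E$ be the following finite set of patterns in the variables $\xi,\eta$, where $0\le i<k$:
$$
\begin{aligned}
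&\text{(E1)}&& a\,\xi^kb^i\,a\,\xi^{\lambda_i}b^{\mu_i+1},\\
&\text{(E2)}&& a\,\xi^kb^i\,a\,b^j\,a &&(0\le j<\mu_i),\\
&\text{(E3)}&& a\,\xi^k\eta^kb^{k+i}\,a\,\xi^{\lambda_i}b^{\mu_i+j}\,a &&(0\le j<\lambda_i).
\end{aligned}
$$
An *error* in a word is a factor that belongs to $L(\delta)$ for some $\delta\in\mathcal E$.

**Lemma 5.** *Let $U=[n_0,\dots,n_\ell]$.*

1. *If $U$ has no error, then $n_{s+1}=g(n_s)$ for all $s<\ell$.*
2. *If $n_{s+1}=g(n_s)$ for all $s<\ell$, and no number occurs more than twice in the sequence, then $U$ has no error.*

*Proof.* (1) Suppose that $n_s=kd+i$ and $n_{s+1}\ne\lambda_id+\mu_i$. We exhibit an error.

- If $n_{s+1}>\lambda_id+\mu_i$, use (E1) with $\xi=b^d$.
- If $n_{s+1}<\mu_i$, use (E2) with $\xi=b^d$ and $j=n_{s+1}$.
- Otherwise $n_{s+1}=\lambda_id'+\mu_i+j$ with $0\le d'<d$ and $0\le j<\lambda_i$. Use (E3) with $\xi=b^{d'}$ and $\eta=b^{d-d'-1}$.

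(2) Suppose that $u^4$ is a factor of $U$ and that $u$ contains exactly $e\ge1$ letters $a$. Consider the possibly empty runs of $b$ following the first, the $(e+1)$-st and the $(2e+1)$-st $a$ of $u^4$. Each is terminated by an $a$ inside $u^4$, and all three have the same length. Then some number occurs three times in the sequence, a contradiction. So $u^4$ can be a factor of $U$ only if $u\in b^*$.

Every variable of a pattern in $\mathcal E$ appears there as a $k$-th power, and $k\ge4$. Any error therefore has $\xi=b^d$ and, in case (E3), $\eta=b^{d'}$, for some $d,d'\ge0$.

An error of type (E1) now exhibits an entry $kd+i$ followed by an entry greater than $g(kd+i)$. An error of type (E2) exhibits an entry $kd+i$ followed by $j<\mu_i\le g(kd+i)$. An error of type (E3) exhibits an entry $n=k(d+d'+1)+i$ followed by
$$\lambda_id+\mu_i+j<\lambda_i(d+1)+\mu_i\le g(n).$$
Each case contradicts the hypothesis. ∎

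### 4.3 Proof of Theorem A

**A fixed pattern.** Let $Z=\{z,v,w\}$. For $n\ge1$, put
$$V_n=z\,v^n\,z\,w\,z\,z .$$
Let $T_n$ consist of the following tests, in an order independent of $n$. Here $c$ ranges over $\Sigma$.

- (a) $(z,c)$ for $c\ne a$; $(v,c)$ for $c\ne b$; $(zvz,\,aa)$; and $(v,\,bb)$.
- (b) $(w,c)$ for $c\notin\{a,b\}$.
- (c) $(V_n,\delta)$ for $\delta\in\mathcal E$.

Suppose that $h$ is admissible. The single-letter tests give $h(z)\in a^+$, $h(v)\in b^*$ and $h(w)\in\{a,b\}^*$. Since $h(zvz)$ avoids $aa$, we have $h(z)=a$ and $h(v)\ne\varepsilon$. Since $h(v)$ avoids $bb$, we have $h(v)=b$. Thus
$$h(V_n)=a\,b^n\,a\,h(w)\,a\,a$$
encodes a sequence that starts with $n$ and ends with $0$. It has no error, so $n\in H$ by Lemma 5(1).

Conversely, let $n\in H$. Put $n_s=g^s(n)$, and let $\ell\ge1$ be least with $n_\ell=0$. The numbers $n_0,\dots,n_\ell$ are distinct. Set
$$h(z)=a,\qquad h(v)=b,\qquad h(w)=b^{n_1}a\,b^{n_2}\cdots a\,b^{n_\ell}.$$
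Then $h(V_n)=[n_0,\dots,n_\ell,0]$. Since $g(0)=0$, Lemma 5(2) shows that this word has no error. The tests (a) and (b) are not triggered either, so $h$ is admissible. It is also tame, because the longest run of $a$ in $h(V_n)$ is the final $a^3$.

The second entries of the tests do not depend on $n$. Hence all the patterns $\beta_{T_n}$ are one and the same pattern $\beta_\Sigma$. By Proposition 3,
$$L(\alpha_{T_n})=L(\beta_\Sigma)\iff n\notin H .$$
The pattern $\alpha_{T_n}$ is computable from $n$, and its variables are those of $\beta_\Sigma$ together with $z,v,w$. This proves $\Pi^0_1$-completeness under restriction 1.

**Bounded frequency.** Now take $Z=\{v_0,\dots,v_{2n},w\}$, with $z=v_0$. Let $c_i=a$ for even $i$ and $c_i=b$ for odd $i$. Replace $V_n$ by
$$z\,v_1v_3\cdots v_{2n-1}\,z\,w\,z\,z ,$$
and replace the tests (a) by
$$(v_i,c)\ \text{ for }c\ne c_i,\qquad\text{and}\qquad (v_iv_{i+1}v_i,\ c_ic_i),\qquad 0\le i<2n .$$
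If $h$ triggers none of these and $h(v_i)\ne\varepsilon$ for some $i<2n$, then $h(v_i)=c_i$ and $h(v_{i+1})\ne\varepsilon$. By induction, an admissible $h$ has $h(v_i)=c_i$ for all $i<2n$. Conversely, setting $h(v_i)=c_i$ for all $i\le2n$ triggers none of these tests. The preceding argument therefore applies unchanged, and the two patterns are equivalent exactly when $n\notin H$.

Each variable of $Z$ occurs at most $(q-1)+3+4|\mathcal E|$ times in total in the first entries of the tests. It therefore occurs at most $2q+8|\mathcal E|+5$ times in the resulting pattern. The number of occurrences of any other variable is bounded independently of $q$ and $n$. This proves the theorem under restriction 2. ∎

**Corollary 6.** *Over every finite alphabet with at least two letters:*

1. *No sound, recursively enumerable proof system proves all equivalences of patterns. In particular, the Ohlebusch–Ukkonen criterion fails.*
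2. *No computable function of two inequivalent patterns bounds the length of a shortest word distinguishing their languages.*
3. *No algorithm transforms every pattern into a shortest equivalent pattern.*

*Proof.* A proof system as in (1) would make equivalence recursively enumerable. The Ohlebusch–Ukkonen criterion, or a bound as in (2), would make it decidable. For (3), the language $L(\beta_\Sigma)$ has finitely many shortest patterns up to renaming variables. A minimisation algorithm together with this fixed finite list would decide equivalence to $\beta_\Sigma$. ∎

## 5. Non-learnability

We prove Theorem B. Let $Z=\{z\}$, and let $T$ consist of the tests
$$(z,c)\ \text{ for }c\in\Sigma\setminus\{a,b\},\qquad (z^2,aba),\quad (z^2,bab),\quad (z^3,a^3),\quad (z^4,b^4).$$
Put $\alpha=\alpha_T$. The variable $z$ occurs $2(q-2+11)+1=2q+19$ times in $\alpha$. Every other variable occurs at most four times. We identify an assignment $h$ with the word $h(z)$.

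The tests have two properties.

**(i)** *A word in which some letter occurs exactly once is not admissible.* This is clear if the word contains a letter outside $\{a,b\}$ or has length one. Otherwise it is $a^iba^j$ or $b^iab^j$ with $i+j\ge1$, and its square contains $aba$ or $bab$.

**(ii)** *Put $P=aabb$ and $Q=aabbb$. Every word of $\{P,Q\}^+$ is admissible and tame.* Indeed, in any power of such a word, every maximal run of $a$ has length two and every maximal run of $b$ has length two or three.

**Proposition 7.** *For every finite $F\subseteq L(\alpha)$ there is $\alpha'\in\mathcal P_{6q+57}$ with $F\subseteq L(\alpha')\subsetneq L(\alpha)$.*

*Proof.* Each $u\in F$ can be written as $\sigma_u(\alpha)$, where no letter occurs exactly once in $\sigma_u(z)$. To see this, take any substitution generating $u$. If it lacks this property, then (i) and Lemma 1 replace it by one that erases $z$.

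Partition the positions of $\sigma_u(z)$ into sets of size two or three, so that the positions in each set carry the same letter. Replace the letters in each set by one fresh variable. This gives a constant-free pattern $\gamma_u$ that generates $\sigma_u(z)$.

Use disjoint variables for different $u$, and let $\gamma$ be the concatenation of all the $\gamma_u$. Every variable of $\gamma$ occurs two or three times. Moreover, $\sigma_u(z)\in L(\gamma)$ for every $u\in F$, since the other factors of $\gamma$ can be erased.

Let $\alpha'$ be obtained from $\alpha$ by replacing $z$ with $\gamma$. Then $\alpha'$ has frequency at most $3(2q+19)=6q+57$, and $F\subseteq L(\alpha')\subseteq L(\alpha)$.

To show that the last inclusion is strict, put $\ell=|\gamma|+1$ and
$$U=\prod_{i=1}^{\ell}QP^iQ .$$
The occurrences of $bbb$ in $U$ are exactly the ends of the displayed copies of $Q$. Hence each factor $QP^iQ$, for $1\le i\le\ell$, occurs exactly once in $U$.

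Suppose that $U=\rho(\gamma)$. There are fewer than $\ell$ boundaries between images of consecutive symbols of $\gamma$. So some displayed factor $QP^iQ$ lies inside the image of a single variable occurrence. That variable occurs at least twice, which is a contradiction. Thus $U\notin L(\gamma)$.

By (ii) and Lemma 2, there is $R\in L(\alpha)$ such that $\tau(\alpha)=R$ forces $\tau(z)=U$. Every word of $L(\alpha')$ has the form $\tau(\alpha)$ with $\tau(z)\in L(\gamma)$. Hence $R\notin L(\alpha')$. ∎

By Proposition 7, $L(\alpha)$ has no telltale in any class containing the languages of $\mathcal P_{6q+57}$. No such class is learnable.

Given any finite labelled sample for $\alpha$, apply the proposition to its positive examples. The resulting pattern $\alpha'$ is also consistent with the negative examples, since $L(\alpha')\subseteq L(\alpha)$. So the sample is not a teaching set. This proves Theorem B. ∎

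## 6. Alphabets that are large relative to the frequency

We prove Theorem C. Throughout this section, $q\ge2m+3$.

### 6.1 Decoding and equivalence

Write $\alpha\in\mathcal P_m$ as
$$\alpha=U_0c_1U_1\cdots c_nU_n,\qquad c_i\in\Sigma,\quad U_i\in X^* .$$
The words $U_i$ are the *blocks* of $\alpha$. A letter is *safe* for a variable $x$ if it differs from every constant bordering a block that contains $x$. Each variable has at least $q-2m\ge3$ safe letters.

A *coding substitution of width $\ell$* for $\alpha$ is defined as follows. For each variable $x$ of $\alpha$, choose distinct safe letters $a_x,b_x$. Let $\sigma(x)$ be a product of $\ell$ *segments* $a_xb_x^{\,e}a_x$. The exponents satisfy $e\ge3$ and are pairwise distinct over all segments of all variables.

We also allow one *marker* letter to be inserted between two segments of one word $\sigma(x)$. The marker must be safe for $x$ and different from all the letters $a_y,b_y$.

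In the words $\sigma(U_i)$, the maximal runs of length at least three are exactly the middles of the segments. So each segment occurs in these words only at its displayed positions.

**Lemma 8.** *Let $\sigma$ be a coding substitution for $\alpha$. Let $\gamma=V_0c_1V_1\cdots c_nV_n$ with $V_i\in X^*$, and suppose that $\tau(\gamma)=\sigma(\alpha)$.*

1. *We have $\tau(V_i)=\sigma(U_i)$ for all $i$.*
2. *Call a segment intact if each of its occurrences in the words $\tau(V_i)$ lies inside the image of a single variable occurrence. All but at most $|\gamma|$ segments are intact.*
3. *Suppose an intact segment $G_x$ of $\sigma(x)$ is chosen for every variable $x$ of $\alpha$. For each variable $y$ of $\gamma$, form $\psi(y)$ by reading $\tau(y)$ from left to right and writing $x$ for each occurrence of $G_x$. Then $\psi(\gamma)=\alpha$.*

*Proof.* The word $\sigma(U_{i-1})$ avoids $c_i$ for every $i$. So the displayed constants form the leftmost embedding of $c_1\cdots c_n$ as a subsequence of $\sigma(\alpha)$. The word $\sigma(U_i)$ also avoids $c_i$, so they form the rightmost embedding as well. The embedding is therefore unique, which gives (1).

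Each boundary between consecutive symbols of $\gamma$ cuts at most one segment occurrence. This gives (2).

For (3), reading the chosen segments in $\sigma(U_i)$ produces $U_i$. Since they are intact, reading them in the same word $\tau(V_i)$ produces $\psi(V_i)$. ∎

**Proposition 9.** *Let $\alpha\in\mathcal P_m$, and let $\gamma$ be any pattern with $\gamma(\varepsilon)=\alpha(\varepsilon)$. Then $L(\alpha)\subseteq L(\gamma)$ if and only if $\alpha$ is a morphic image of $\gamma$.*

*Proof.* If the inclusion holds, apply Lemma 8 to a coding substitution of width $|\gamma|+1$. The converse always holds. ∎

Equivalent patterns have the same shortest word. Hence two patterns of $\mathcal P_m$ are equivalent exactly when each is a morphic image of the other. This is decidable.

### 6.2 Telltales

**Proposition 10.** *Given $\alpha\in\mathcal P_m$, one can compute a telltale for $L(\alpha)$ within $\mathcal P_m$ that contains $\alpha(\varepsilon)$.*

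*Proof.* If deleting all occurrences of some variable of $\alpha$ leaves a pattern of which $\alpha$ is a morphic image, make this deletion. Repeat as long as possible. This is effective and preserves both the language and membership in $\mathcal P_m$.

Afterwards, a morphism $\psi$ with $\psi(\alpha)=\alpha$ erases no variable of $\alpha$. By comparing lengths, it maps each such variable to a single symbol. Therefore
$$\psi(\alpha)=\alpha\quad\Longrightarrow\quad\psi(x)=x\text{ for every variable $x$ of }\alpha. \tag{2}$$

For each variable $x$ of $\alpha$, choose a coding substitution $\sigma_x$ of width $2|\alpha|+2$ with a marker after the first $|\alpha|+1$ segments of $\sigma_x(x)$. This is possible because, once the marker is chosen, every variable still has two other safe letters. Let $F$ consist of $\alpha(\varepsilon)$ and all the words $\sigma_x(\alpha)$.

Suppose that $\gamma\in\mathcal P_m$ and $F\subseteq L(\gamma)\subseteq L(\alpha)$. Then $\gamma(\varepsilon)=\alpha(\varepsilon)$. By Proposition 9 there is a morphism $\varphi$ with $\varphi(\alpha)=\gamma$. Since the two patterns have equally many constants, $\varphi$ maps the variables of $\alpha$ into $X^*$.

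Fix a variable $x$, occurring $d$ times in $\alpha$. Choose $\tau$ with $\tau(\gamma)=\sigma_x(\alpha)$, and put $\rho=\tau\circ\varphi$. Apply Lemma 8 to the equation $\rho(\alpha)=\sigma_x(\alpha)$. Every variable has an intact segment. Moreover, $\sigma_x(x)$ has an intact segment $G$ before the marker and an intact segment $G'$ after it.

Use Lemma 8(3) and (2), first with $G_x=G$ and then with $G_x=G'$. It follows that $\rho(x)$ contains exactly one occurrence of each of $G$ and $G'$. The images of the blocks contain only $d$ occurrences of each. So the first copy of $\rho(x)$ contains the first of these occurrences of both $G$ and $G'$, and hence also the marker between them.

The images of the blocks contain the marker letter exactly $d$ times. Thus it occurs exactly once in $\rho(x)$, and it does not occur in $\rho(y)$ for any other variable $y$ of $\alpha$. Consequently, some variable $x'$ occurs exactly once in $\varphi(x)$ and in no other $\varphi(y)$.

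Choose such an $x'$ for each $x$. The morphism that sends each $x'$ to $x$ and erases all other variables maps $\gamma$ to $\alpha$. Hence $L(\gamma)=L(\alpha)$. ∎

By Angluin's theorem, $\mathcal P_m$ is learnable by a computable learner.

### 6.3 Teaching sets

For a set $S$ of variables, let $\gamma|_S$ be obtained from $\gamma$ by deleting all variables outside $S$. Constants are kept.

**Lemma 11.** *Let $\alpha$ have $d$ variables, and put $B=(|\alpha|+1)(1+2m^2)^{d+1}$. Let $\gamma\in\mathcal P_m$ satisfy $\gamma(\varepsilon)=\alpha(\varepsilon)$. If $\gamma|_S$ is a morphic image of $\alpha$ whenever $|S|\le B$, then so is $\gamma$.*

*Proof.* Consider two distinct positions $i,j$ of $\gamma$ that carry the same variable. Let $u$ be the longest common suffix of $\gamma[1..i-1]$ and $\gamma[1..j-1]$. Let $v$ be the longest common prefix of the suffixes $\gamma[i..]$ and $\gamma[j..]$. The *delimiters* of the pair are the symbols immediately before these two copies of $u$ and immediately after these two copies of $v$. There are at most four.

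Let $S_0$ be the set of variables that end a block of $\gamma$. Obtain $S_{e+1}$ from $S_e$ by adding every variable that is a delimiter of a pair of occurrences of a variable in $S_e$. Then $|S_0|\le|\alpha|+1$ and $|S_{e+1}|\le(1+2m^2)|S_e|$.

By hypothesis, $\varphi(\alpha)=\gamma|_{S_{d+1}}$ for some morphism $\varphi$. As before, $\varphi$ maps the variables of $\alpha$ into $X^*$. For $0\le e\le d+1$, consider the set of variables $x$ of $\alpha$ such that $\varphi(x)$ contains a variable of $S_e$. These $d+2$ sets form a nondecreasing chain, so they coincide for some consecutive indices $e,e+1$.

Put $S=S_{e+1}$ and $\varphi'(x)=\varphi(x)|_S$. Then $\varphi'(\alpha)=\gamma|_S$, and every nonempty $\varphi'(x)$ contains a variable of $S_e$.

Call a position of $\gamma$ *retained* if it carries a constant or a variable of $S$. Attach every other position to the next retained position on its right. Since $S_0\subseteq S$, that position exists and carries a variable. The factorisation $\varphi'(\alpha)=\gamma|_S$ thus extends to a factorisation of $\gamma$, with one piece for each symbol of $\alpha$. The piece for a constant is that constant. It remains to show that any two occurrences of a variable $x$ receive the same piece.

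If $\varphi'(x)$ is empty, both pieces are empty. Otherwise write $\varphi'(x)=ff'$, where $f'$ starts with a variable of $S_e$. Let $i,j$ be the positions in $\gamma$ at which the two copies of $f'$ start, and define $u,v$ as above.

All delimiters of this pair are retained. Hence $u|_S$ is the longest common suffix of $\gamma[1..i-1]|_S$ and $\gamma[1..j-1]|_S$. Likewise, $v|_S$ is the longest common prefix of $\gamma[i..]|_S$ and $\gamma[j..]|_S$. So $f$ is a suffix of $u|_S$, and $f'$ is a prefix of $v|_S$.

The symbol before either copy of $u$, if there is one, is retained. Both pieces therefore consist of the longest suffix of $u$ with exactly $|f|$ retained symbols, followed by the shortest prefix of $v$ with exactly $|f'|$ retained symbols. They are equal. ∎

We now construct a teaching set for $\alpha\in\mathcal P_m$. As positive examples, take the telltale of Proposition 10. As negative examples, take

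- all words shorter than $\alpha(\varepsilon)$;
- one word of $L(\gamma')\setminus L(\alpha)$ for each $\gamma'\in\mathcal P_m$, up to renaming, that has at most $B$ variables and satisfies $\gamma'(\varepsilon)=\alpha(\varepsilon)$ and $L(\gamma')\not\subseteq L(\alpha)$.

This sample is finite, since each such $\gamma'$ has length at most $|\alpha|+mB$.

Let $\gamma\in\mathcal P_m$ be consistent with the sample. It generates $\alpha(\varepsilon)$ and no shorter word, so $\gamma(\varepsilon)=\alpha(\varepsilon)$. If $|S|\le B$, then $L(\gamma|_S)\subseteq L(\gamma)$ contains no negative example, and hence $L(\gamma|_S)\subseteq L(\alpha)$. By Proposition 9, each such $\gamma|_S$ is a morphic image of $\alpha$.

Lemma 11 now gives $L(\gamma)\subseteq L(\alpha)$. Since $L(\gamma)$ contains the telltale, $L(\gamma)=L(\alpha)$. This completes the proof of Theorem C. ∎

For each of the three properties, the least frequency at which it fails is thus $\Theta(q)$. We have not determined the exact thresholds.

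## References

[1] D. Angluin. Finding patterns common to a set of strings. *J. Comput. System Sci.* 21 (1980), 46–62.

[2] D. Angluin. Inductive inference of formal languages from positive data. *Information and Control* 45 (1980), 117–135.

[3] J. Bremer and D. D. Freydenberger. Inclusion problems for patterns with a bounded number of variables. *Information and Computation* 220–221 (2012), 15–43.

[4] J. H. Conway. Unpredictable iterations. *Proc. 1972 Number Theory Conference*, University of Colorado, 49–52.

[5] D. D. Freydenberger and D. Reidenbach. Bad news on decision problems for patterns. *Information and Computation* 208 (2010), 83–96.

[6] Z. Gao. The teaching complexity of erasing pattern languages with bounded variable frequency. arXiv preprint, May 2019.

[7] K. Jansen, D. Nowotka, L. Pirotton, C. Wambsganz and M. Wiedenhöft. An analysis of decision problems for relational pattern languages under various constraints. arXiv:2610.07119, 2026.

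[8] T. Jiang, E. Kinber, A. Salomaa, K. Salomaa and S. Yu. Pattern languages with and without erasing. *Int. J. Comput. Math.* 50 (1994), 147–163.

[9] T. Jiang, A. Salomaa, K. Salomaa and S. Yu. Decision problems for patterns. *J. Comput. System Sci.* 50 (1995), 53–63.

[10] M. Minsky. *Computation: Finite and Infinite Machines.* Prentice-Hall, 1967.

[11] A. R. Mitchell. Learnability of a subclass of extended pattern languages. *Proc. COLT 1998*, 64–71.

[12] D. Nowotka and M. Wiedenhöft. The equivalence problem of E-pattern languages with regular constraints is undecidable, arXiv:2411.07275; and The equivalence problem of E-pattern languages with length constraints is undecidable, *Proc. CPM 2025*, arXiv:2411.06904.

[13] E. Ohlebusch and E. Ukkonen. On the equivalence problem for E-pattern languages. *Theoret. Comput. Sci.* 186 (1997), 231–248.

[14] D. Reidenbach. A non-learnable class of E-pattern languages. *Theoret. Comput. Sci.* 350 (2006), 91–102.

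[15] D. Reidenbach. An examination of Ohlebusch and Ukkonen's conjecture on the equivalence problem for E-pattern languages. *J. Autom. Lang. Comb.* 12 (2007), 407–426.

[16] D. Reidenbach. Discontinuities in pattern inference. *Theoret. Comput. Sci.* 397 (2008), 166–193.

[17] T. Shinohara. Polynomial time inference of extended regular pattern languages. *RIMS Symposia on Software Science and Engineering* (1982), LNCS 147, 115–127.

[18] S. M. Mousawi and S. Zilles. Learning erasing equal-length relational pattern languages in the limit from positive data over binary alphabets. arXiv:2610.39156, 2026.
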